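\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\sL}{\mathscr L}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tb}{\widetilde\Box}

\begin{document}

\title[No infinite spin for blow-up profiles]{No infinite spin for blow-up profiles of the cubic wave equation and related systems}
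\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the focusing semilinear wave equation on the line, Merle and Zaag \cite{MZ07} proved that at a non-characteristic blow-up point the rescaled solution converges to one self-similar profile. Their proof uses an explicit list of all profiles. In higher dimensions there is no such list, and the known convergence theorems concern solutions that approach the Lorentz transforms of the space-independent profile.

We prove convergence to a single profile at every non-characteristic point, for arbitrary data, for the cubic equation in $\rr^3$ and the cubic and quintic equations in $\rr^2$. The same holds for every system in these dimensions whose potential is a homogeneous polynomial of at most conformal degree. It follows that the blow-up surface has a unique tangent cone at each such point. We also treat global solutions that decay at the self-similar rate.
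\end{abstract}

\maketitle

\section{Introduction and main results}

The focusing cubic wave equation $\partial_t^2u-\Delta u=u^3$ in $\rr^3$ is the basic example of a system
\begin{equation}\label{eq;nlw}
 \Box u:=\partial_t^2u-\Delta u=f(u),\qquad (u,u_t)|_{t=0}\in H^1_\loc(\rr^N)\times L^2_\loc(\rr^N),
\end{equation}
where $u$ takes values in $\rr^m$, $f=\nabla F$, and $F$ is a homogeneous polynomial of degree $p+1$. We impose no sign condition on $F$. Throughout the paper
$$
 N\in\{2,3\},\qquad 2\le p\le p_c:=1+\frac4{N-1},\qquad a:=\frac2{p-1}.
$$
For $p=p_c$ the system is conformally invariant. The real and complex equations $\Box u=|u|^{p-1}u$ with $(N,p)=(3,3),(2,3),(2,5)$ are included. They are the only pure power equations with $N\ge2$ and $1<p\le p_c$ whose nonlinearity is smooth.

Since $H^1\subset L^{2p}$, the problem \eqref{eq;nlw} is locally well posed. By finite speed of propagation the solution has a maximal domain
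$$\cD=\{(t,x):0\le t<T(x)\},$$
where $T>0$ is either identically infinite or $1$-Lipschitz (see \cite{Al95}). In the second case $u$ is a blow-up solution, and the graph of $T$ is its blow-up surface.

\begin{definition}\label{df;nonchar}
A point $x_0$ with $T(x_0)<\infty$ is \textbf{non-characteristic}, with slope $\delta\in(0,1)$, if $T(x)\ge T(x_0)-\delta|x-x_0|$ for all $x$ near $x_0$.
\end{definition}

The shape of the singularity at $x_0$ is described by the similarity variables
\begin{equation}\label{eq;sim}
 w(s,y)=r^a\,u\bigl(T(x_0)-r,\;x_0+ry\bigr),\qquad r=e^{-s}.
\end{equation}
The backward light cone becomes the cylinder over the unit ball $B\subset\rr^N$. We write $\bw=(w,w_s)$ and $\cH=H^1(B)\times L^2(B)$. For the scalar pure power equation, Merle and Zaag \cite{MZ05a,MZ05b} proved that $\bw(s)$ stays bounded in $\cH$ when $x_0$ is non-characteristic. The candidates for its limit are the following.

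\begin{definition}
A function $Q\in H^1(B)$ is a \textbf{profile} if $|t|^{-a}Q(x/|t|)$ solves $\Box u=f(u)$ in the cone $\{|x|<-t\}$.
\end{definition}

The Lorentz group acts on profiles, and so do the orthogonal symmetries of $F$. Hence a nonzero profile is never isolated. For the scalar pure power equation, the orbits of the nonzero constant profiles are
\begin{equation}\label{eq;kappa}
 \pm\kappa_d(y)=\pm\frac{\bigl(a(a+1)(1-|d|^2)\bigr)^{a/2}}{(1+d\cdot y)^{a}},\qquad |d|<1 .
\end{equation}
Even if $w(s)$ approaches the set of profiles, it might keep rotating, keep changing its boost, or wander in a continuum of inequivalent profiles. Collisions in the $n$-body problem present the same difficulty, with central configurations in place of profiles. There it is called \emph{the problem of infinite spin}, and we borrow the name.

\textbf{Problem 1}: \emph{At a non-characteristic point, does $w(s)$ converge to a single profile as $s\to\infty$?}

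On the line, Merle and Zaag \cite{MZ07} answered this positively for the scalar pure power equation. They showed that \eqref{eq;kappa} lists all nonzero profiles and then analyzed the flow near this family. In \cite{MZ08} they deduced that $T$ is $C^1$ on the set of non-characteristic points. The method extends to radial solutions away from the origin \cite{MZ11}. A recent account is \cite{Za26}.

In higher dimensions, the convergence results we know of all concern the family \eqref{eq;kappa}. Caffarelli and Friedman \cite{CF86} worked under positivity and monotonicity conditions on the data. For $p<p_c$, Merle and Zaag \cite{MZ16,MZ15} proved convergence, and differentiability of $T$, under the assumption that $\bw$ enters a small neighborhood of \eqref{eq;kappa}. Stability theorems for this kind of blow-up were obtained, among others, by Donninger and Sch\"orkhuber \cite{DS12}, Burtscher and Donninger \cite{BD17}, and Kadar and Li \cite{KL26}. For general data, Alexakis and Shao \cite{AS17} used Carleman estimates to restrict how the energy is distributed in the cone.

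As explained in \cite{MZ15}, the one-dimensional program stops because the profiles have not been classified for $N\ge2$. The list \eqref{eq;kappa} is certainly incomplete: for $N=p=3$, Bizo\'n, Breitenlohner, Maison and Wasserman \cite{BBMW10} found infinitely many other radial profiles. Nor is uniqueness of a limiting shape automatic for polynomial wave equations. For the quintic equation in $\rr^3$, Chen, Holmer and Shen \cite{CHS26} recently gave a counterexample to soliton resolution with fixed profiles.

Our main result answers \textbf{Problem 1} for \eqref{eq;nlw}. It needs no assumption on the data, and no classification, isolation or nondegeneracy of the profiles.

\begin{theorem}\label{thm;blowup}
Let $x_0$ be a non-characteristic point of a solution of \eqref{eq;nlw}. Then there are a profile $Q\ne0$ and constants $C,\gamma>0$ such that, for all large $s$,
$$\|w(s)-Q\|_{H^1(B)}+\|w_s(s)\|_{L^2(B)}\le Cs^{-\gamma}.$$
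\end{theorem}

The profile in turn determines the blow-up surface to first order.

\begin{theorem}\label{thm;cone}
The blow-up surface has a unique tangent cone at every non-characteristic point $x_0$. That is, the limit
$$\lim_{\lambda\downarrow0}\frac{T(x_0+\lambda x)-T(x_0)}{\lambda}$$
exists, locally uniformly in $x\in\rr^N$.
\end{theorem}

\begin{remark}
One should not expect this limit to be linear in $x$. The nonconstant profiles of \cite{BBMW10} become singular on a sphere outside $\overline B$, so the corresponding solutions are singular on a round cone.
\end{remark}

\begin{remark}
The convergence in Theorem \ref{thm;blowup} also holds for the cubic Klein--Gordon equation in $\rr^3$ (Remark \ref{rem;KG}). We make no claim about characteristic points. We also do not treat $|u|^{p-1}u$ when $p$ is not an odd integer, because our proof needs an analytic potential.
\end{remark}

The plan of the proof comes from Wang and Yu \cite{WY26}. Going beyond the work of Moeckel and Montgomery \cite{MM25}, they excluded infinite spin in the $n$-body problem with no isolation hypothesis. They do not divide by the symmetry group. They view the rescaled motion as a perturbed damped gradient system, apply the \L ojasiewicz inequality near its whole limit set, and add a decaying tail to the Lyapunov function of Haraux and Jendoubi \cite{HJ98}. For partial differential equations, the use of this inequality goes back to Simon \cite{Si83}; see \cite{HJ99} for damped waves.

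In \cite{WY26,HJ98,HJ99} the damping controls the whole velocity. This fails in our main case $p=p_c$, where energy is lost only through $\partial B$. We overcome this in two steps. First, a unique continuation theorem from the light cone (Section \ref{sec;uc}) shows that the loss through $\partial B$ does control the interior motion, provided it is averaged over the past and the future. Second, we prove a finite-length theorem that works with such nonlocal control (Section \ref{sec;length}). Its Lyapunov function is a time average of the energy plus a tail.

A similar question arises for global solutions. For $N=p=3$, solutions that behave like $\sqrt2/t$ were observed numerically by Bizo\'n and Zengino\u glu \cite{BZ09} and constructed in \cite{DZ14,DN23}. Duyckaerts and Negro \cite[Conjecture 1]{DN23} conjectured that every global solution which does not scatter approaches one self-similar solution inside the light cone. We consider the following class.

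\begin{definition}
A smooth solution on $[0,\infty)\times\rr^N$ with compactly supported data has \textbf{self-similar decay} if $|u(t,x)|\le C(1+t)^{-a}$ for some constant $C$.
\end{definition}

\begin{theorem}\label{thm;global}
Let $p=p_c$ and let $u$ have self-similar decay. Then there is a profile $Q$ such that $t^au(t,t\,\cdot)\to Q$ in $L^k(B)$ as $t\to\infty$, for every $k\in[1,\infty)$. Moreover $Q=0$ if and only if $u\in L^{p+1}([0,\infty)\times\rr^N)$.
\end{theorem}

\begin{remark}
For $N=p=k=3$ this is the convergence of $u$ predicted in \cite{DN23}. That conjecture allows more general data, assumes no rate of decay, and contains further assertions about $u_t$ and the exterior of the cone. We do not prove it in that generality.
\end{remark}

\section{Equations in similarity variables}\label{sec;sim}

We use two standard facts from the local theory. On a compact backward light cone contained in $\cD$, the pair $(u,u_t)$ is the restriction of a continuous curve in $H^1(\rr^N)\times L^2(\rr^N)$. All data that are close enough to those of $u$ on the base of this cone give solutions on the cone, and these depend continuously on the data in the same norm.

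The change of variables \eqref{eq;sim} can be made about any vertex in place of $(T(x_0),x_0)$. It gives
\begin{equation}\label{eq;derivs}
 \nabla w=r^{a+1}\nabla u,\qquad w_s+y\cdot\nabla w+aw=r^{a+1}u_t,\qquad \sL w=r^{a+2}\Box u,
\end{equation}
where
$$
 \sL w=w_{ss}+2y\cdot\nabla w_s+(2a+1)w_s+Lw,\qquad L=(y\cdot\nabla+a)(y\cdot\nabla+a+1)-\Delta .
$$
Thus \eqref{eq;nlw} becomes $\sL w=f(w)$.

For $R\ge1$ let $B_R=\{|y|<R\}$ and $\cH_R=H^1(B_R)\times L^2(B_R)$. Since $a\ge(N-1)/2$, we have $a+1-N/2\ge1/2$ and $a-N/6\ge1/6$. Therefore
\begin{equation}\label{eq;scaling}
 \|\bw(s)\|_{\cH_R}\le Ce^{-s/6}\bigl(\|\nabla_{t,x}u\|_{L^2}+\|u\|_{L^6}\bigr),\qquad s\ge0,
\end{equation}
with the norms of $u$ taken at the corresponding time. By finite speed of propagation, the equation $\sL z=0$ defines a semigroup $S(s)$ on $\cH_R$, with no boundary condition. By a solution of $\sL z=G$, where $G\in L^1_\loc(L^2(B_R))$, we mean a function $z$ such that $\bz=(z,z_s)$ satisfies
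\begin{equation}\label{eq;duhamel}
 \bz(s)=S(s-s_0)\bz(s_0)+\int_{s_0}^sS(s-\sigma)\bigl(0,G(\sigma)\bigr)\,d\sigma,\qquad s\ge s_0 .
\end{equation}

\begin{lemma}\label{lem;linear}
We have $\|S(s)\|\le Ce^{-s/6}$. If $\sL z=G$ on $I\times B_R$, where $I=[s_0,s_0+1]$, then
\begin{equation}\label{eq;strichartz}
 \|z\|_{L^{p+1}(I;L^{2p+2})}\le C\bigl(\|\bz(s_0)\|_{\cH_R}+\|G\|_{L^1(I;L^2)}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Take $s_0=0$ and return to the variables $(t,x)$. Extend the data to $\rr^N$ by a bounded extension operator, and extend the source by zero. On a time interval of length one, the energy inequality bounds the resulting solution in $H^1\times L^2$. For $G=0$, the first claim now follows from \eqref{eq;scaling}. For $N=2$, \eqref{eq;strichartz} follows from the Sobolev embedding. For $N=3$ we have $p+1\le4$, and it follows from the Strichartz estimate \cite{LS95}
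$$\|u\|_{L^5_tL^{10}_x}\le C\bigl(\|\nabla_{t,x}u(t_0)\|_{L^2}+\|\Box u\|_{L^1_tL^2_x}\bigr),$$
where $t_0$ is the initial time.
\end{proof}

\begin{lemma}\label{lem;compact}
Let $\sL z_n=G_n$ on $[-s_n,\infty)\times B_R$, where $s_n\to\infty$, and suppose
$$\|\bz_n(s)\|_{\cH_R}+\|G_n(s)\|_{L^2}\le C(1+|s|)^2 .$$
Then a subsequence of $z_n$ converges in $L^p_\loc(\rr;L^{2p})$. If moreover $G_n\to G$ in $L^1_\loc(\rr;L^2)$, then $\bz_n(s)$ converges in $\cH_R$, locally uniformly in $s$, to a solution of $\sL z=G$.
\end{lemma}

\begin{proof}
For each bounded interval $I$ the sequence is bounded in $H^1(I\times B_R)$. By Rellich's theorem a subsequence converges in $L^1_\loc(\rr;L^2)$. Interpolation with \eqref{eq;strichartz} gives the first claim. For the second, use \eqref{eq;duhamel} with $s_0=-s_n$. The exponential decay of $S$ shows that $\bz_n(s)$ converges to $\int_{-\infty}^sS(s-\sigma)(0,G(\sigma))\,d\sigma$.
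\end{proof}

Next we recall the Lyapunov functional of Antonini and Merle \cite{AM01}, which was used for $p=p_c$ in \cite{MZ05a}. Put
$$\alpha=a-\frac{N-1}2\ge0,\qquad \rho(y)=(1-|y|^2)^\alpha ,$$
so that $\alpha=0$ exactly when $p=p_c$. For $\phi\in H^1(B)$ define
\begin{gather*}
 \|\phi\|_{\cV}^2=\int_B\bigl(|\nabla\phi|^2-|y\cdot\nabla\phi|^2+a(a+1)|\phi|^2\bigr)\rho\,dy,\\
 J(\phi)=\frac12\|\phi\|_\cV^2-\int_BF(\phi)\rho\,dy .
\end{gather*}
Let $\nu$ be the measure $2\alpha(1-|y|^2)^{\alpha-1}dy$ on $B$ if $\alpha>0$, and the surface measure on $\partial B$ if $\alpha=0$. In both cases $H^1(B)$ maps continuously to $L^2(\nu)$, by the trace theorem.

\begin{proposition}\label{prop;identities}
Let $\sL w=f(w)+g$ on $[s_1,s_2]\times B$, with $g\in L^1(L^2)$, and set $E(s)=\frac12\int_B|w_s|^2\rho\,dy+J(w(s))$. Then
\begin{equation}\label{eq;energy}
 E(s_1)-E(s_2)=\int_{s_1}^{s_2}\!\!\int|w_s|^2\,d\nu\,ds-\int_{s_1}^{s_2}\!\!\int_B g\cdot w_s\,\rho\,dy\,ds .
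\end{equation}
When $\alpha=0$, the first integral involves the derivative of the trace of $w$. Moreover, for $\phi\in C^\infty(\overline B)$,
\begin{equation}\label{eq;averaged}
\begin{aligned}
 \int_{s_1}^{s_2}J'(w)\phi\,ds={}&-\Bigl[\int_B\bigl(w_s+2y\cdot\nabla w+(2a+1)w\bigr)\cdot\phi\,\rho\,dy\Bigr]_{s_1}^{s_2}\\
 &+\int_{s_1}^{s_2}\!\!\int_Bg\cdot\phi\,\rho\,dy\,ds .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
First let $w$ be a smooth solution of $\sL w=G$. Since $N+2\alpha=2a+1$,
$$Lw=-\rho^{-1}\operatorname{div}\bigl(\rho(\nabla w-y\,(y\cdot\nabla w))\bigr)+a(a+1)w .$$
The field under the divergence has zero normal component on $\partial B$. Hence $\int_BLw\cdot\phi\,\rho\,dy=\langle w,\phi\rangle_\cV$. Another integration by parts gives
$$\int_B\bigl(2y\cdot\nabla w_s+(2a+1)w_s\bigr)\cdot w_s\,\rho\,dy=\int|w_s|^2\,d\nu .$$
Multiplying the equation by $w_s\rho$ and by $\phi\rho$, we obtain both identities with $F=0$ and $g=G$.

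These identities extend to all data in $\cH$ and all $G\in L^1(L^2)$ by approximation. Indeed, \eqref{eq;energy} applied to differences shows that $w_s$ converges in $L^2(ds\,d\nu)$. Finally take $G=f(w)+g$ and use $\int f(w)\cdot w_s\,\rho=\frac d{ds}\int F(w)\rho$.
\end{proof}

We need the bound of Merle and Zaag for systems with an arbitrary $F$. We obtain it by averaging \eqref{eq;energy} over the position of the vertex.

\begin{lemma}\label{lem;apriori}
Let $\cK\subset(0,\infty)\times\rr^N$ be compact. If the space-time ball $\{|Y-Y_0|<3\ell\}$ is contained in $\cK\cap\cD$, then
$$\int_{|Y-Y_0|<\ell}\bigl(|u|^2+\ell^2|\nabla_{t,x}u|^2\bigr)\,dY\le C\ell^{N+1-2a}.$$
The constant depends only on $F$, on $\cK$, and on a bound for the data in $H^1\times L^2$ of a ball determined by $\cK$.
\end{lemma}

\begin{proof}
For $P\in\cK\cap\cD$ let $w_P$ be the solution in similarity variables with vertex $P$. The closed cone below $P$ is a compact subset of $\cD$, so $\bw_P(s)\to0$ by \eqref{eq;scaling}. By \eqref{eq;energy}, the total dissipation $\iint|\partial_sw_P|^2\,d\nu\,ds$ equals the value of $E$ at $t=0$. It is therefore at most $C$.

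By \eqref{eq;derivs},
$$\partial_sw_P(s,y)=-r^a\,(au-ru_t+ry\cdot\nabla u)(Y),\qquad Y=P+r(-1,y).$$
By Fubini's theorem, for almost every $P$ this holds almost everywhere with respect to $ds\,d\nu$. Integrate the total dissipation over $|P-Y_0|<3\ell$, change the variable from $P$ to $Y$, and keep only the region $|Y-Y_0|<\ell$, $\ell/2<r<\ell$. We get
$$
 \int_{|Y-Y_0|<\ell}\int_{\ell/2}^{\ell}\!\int r^{2a}\bigl|au(Y)-ru_t(Y)+ry\cdot\nabla u(Y)\bigr|^2\,d\nu(y)\,\frac{dr}r\,dY\le C\ell^{N+1}.
$$
The functions $1,r,ry_1,\dots,ry_N$ are linearly independent in $L^2((\frac12,1)\times\overline B,\,dr\,d\nu)$. So the two inner integrals are at least $c\,\ell^{2a}(|u(Y)|^2+\ell^2|\nabla_{t,x}u(Y)|^2)$.
\end{proof}

\begin{proposition}\label{prop;bound}
If $x_0$ is non-characteristic with slope $\delta$, and $1\le R<1/\delta$, then $\bw(s)$ is bounded in $\cH_R$ for large $s$.
\end{proposition}

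\begin{proof}
Consider the rescaled solutions
\begin{equation}\label{eq;rescaled}
 u_\lambda(t,x)=\lambda^au\bigl(T(x_0)+\lambda t,\;x_0+\lambda x\bigr).
\end{equation}
We must bound their Cauchy data on $\{-1\}\times B_R$ as $\lambda\to0$. By Lemma \ref{lem;apriori}, they are bounded in $H^1$ near each compact subset of $\{t<-\delta|x|\}$. One such subset is the truncated light cone $\{-2\le t\le-1,\ |x|\le R-1-t\}$. Let $n(t)$ be $1$ plus the squared $H^1\times L^2$ norm of $(u_\lambda,\partial_tu_\lambda)$ on its section at time $t$. Then $\int_{-2}^{-1}n\,dt\le C$.

On each section we have $\|u_\lambda\|_{L^{2p}}^p\le Cn^{3/2}$. For $N=3$ this is the Sobolev inequality, as $p\le3$. For $N=2$ the trace theorem bounds $\|u_\lambda\|_{L^4}$ on each section. We then use $p\le5$ and the Gagliardo--Nirenberg inequality $\|\phi\|_{L^{2p}}^p\le C\|\phi\|_{L^4}^2\|\phi\|_{H^1}^{p-2}$.

The energy inequality in the cone now gives $n(t)\le n(t')+C\int_{t'}^tn^2$ for $t'<t$. Choose $t'$ with $n(t')\le C$. By Gronwall's lemma, $n(-1)\le n(t')\exp\bigl(C\int_{-2}^{-1}n\bigr)\le C$.
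\end{proof}

\section{A finite-length theorem for gradient systems with degenerate damping}\label{sec;length}

This section has two parts: a gradient inequality for $J$ near a compact set of critical points, and a criterion for finite length. They correspond to Lemma 3.1 and Theorem 3.2 of \cite{WY26}.

We use the \L ojasiewicz--Simon inequality \cite{Si83} in the following form (see \cite{FM20}). \emph{Let $J$ be a real analytic function on a Hilbert space, and let $Q$ be a critical point at which the Hessian is a Fredholm operator. Then $|J(\phi)-J(Q)|^{1-\theta}\le C\|J'(\phi)\|$ for all $\phi$ near $Q$, with some $C>0$ and $\theta\in(0,1/2]$.}

Let $\cV$ be the closure of $C^\infty(\overline B)$ in the Hilbert space of all $\phi\in H^1_\loc(B)$ with $\|\phi\|_\cV<\infty$. It contains $H^1(B)$ continuously.

\begin{lemma}\label{lem;LS}
The functional $J$ extends to a continuous polynomial on $\cV$. Let $\cC\subset\cV$ be a compact set of critical points on which $J$ has a constant value $J_0$. Then there are $C>0$ and $\theta\in(0,1/2]$ such that
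\begin{equation}\label{eq;LS}
 |J(\phi)-J_0|^{1-\theta}\le C\|J'(\phi)\|_{\cV^*}
\end{equation}
for all $\phi$ in a neighborhood of $\cC$.
\end{lemma}

\begin{proof}
Identify $B$ with the upper hemisphere of $S^N$ by adding the coordinate $y_0=\sqrt{1-|y|^2}$. Then $|\nabla\phi|^2-|y\cdot\nabla\phi|^2$ is the squared spherical gradient, and $\rho\,dy$ is $y_0^{A}$ times the surface measure, where $A=2\alpha+1$.

For $\phi\in C_c^1(\rr^N)$, the weighted Sobolev inequality on the half-space $\{x_N>0\}$ reads \cite{CR13}
$$\|\phi\|_{L^k(x_N^Adx)}\le C\|\nabla\phi\|_{L^2(x_N^Adx)},\qquad k=\frac{2(N+A)}{N+A-2}.$$
Here $N+A=2a+2$, so $k=p+1$. A partition of unity on the closed hemisphere gives $\cV\subset L^{p+1}(\rho\,dy)$. This proves the first claim.

The Hessian at $Q$ is the scalar product of $\cV$ minus the form $\int Df(Q)\phi\cdot\psi\,\rho\,dy$. Approximate $Df(Q)$ in $L^{(p+1)/(p-1)}(\rho\,dy)$ by bounded matrices with compact support in $B$. By H\"older's inequality and Rellich's theorem, the form is a norm limit of compact forms. Hence the Hessian is Fredholm, and \eqref{eq;LS} holds near each point of $\cC$.

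Shrink these neighborhoods so that $|J-J_0|\le1$ on them, and cover $\cC$ by finitely many. The smallest exponent and the largest constant then work on their union.
\end{proof}

In the next theorem, $E_j$ stands for the excess energy at time $j$. The numbers $D_j$ and $Z_j$ stand for the dissipation and the displacement during $[j,j+1]$. All three sequences are extended by zero to $j<0$. We put
$$\omega_j=(1+|j|)^{-4},\qquad (\omega*D)_j=\sum_{k\in\zz}\omega_{j-k}D_k .$$
Since $|k|\ge|j|/2$ or $|j-k|\ge|j|/2$ for all $j,k$, there is a constant $C_0$ with
\begin{equation}\label{eq;omega}
 \omega*\omega\le C_0\,\omega .
\end{equation}

\begin{theorem}\label{thm;length}
Let $E_j\in\rr$, $D_j\ge0$ and $Z_j\ge0$ be bounded sequences, with $E_j\to0$ as $j\to\infty$. Suppose that for some $C>0$ and $\theta\in(0,1/2]$:
\begin{enumerate}
\item[$(i)$] $E_j-E_{j+1}\ge D_j-C\omega_j$ for all large $j$;
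\item[$(ii)$] $|E_j|^{1-\theta}\le C(Z_j+\omega_j)$ for all large $j$;
\item[$(iii)$] for each $\ep>0$ there is $C_\ep$ such that, for all large $j$,
$$Z_j^2\le\ep\,(\omega*Z^2)_j+C_\ep\bigl((\omega*D)_j+\omega_j\bigr).$$
\end{enumerate}
Then $\sum_jZ_j<\infty$. More precisely, $\sum_{k\ge j}Z_k=O(j^{-\gamma})$ for some $\gamma>0$.
\end{theorem}

\begin{proof}
As $E$ is bounded, we may decrease $\theta$ and assume $\theta\le1/3$. Fix $\ep=1/(2C_0)$. Each hypothesis fails for at most finitely many $j\in\zz$, and $\omega_j>0$. After enlarging the constants, all three therefore hold for every $j\in\zz$.

Define $b_j>0$ by $b_j^2=(\omega*D)_j+\omega_j$. Convolve $(iii)$ with $\omega$, use \eqref{eq;omega}, and absorb the first term on the right. This gives
\begin{equation}\label{eq;Zb}
 Z_j^2\le(\omega*Z^2)_j\le Cb_j^2 .
\end{equation}

The energy itself need not drop by $cZ_j^2$ at step $j$. We replace it by
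$$H_j=(\omega*E)_j+M\sum_{k\ge j}\omega_k .$$
If $M$ is large, then $(i)$ and \eqref{eq;omega} give
\begin{equation}\label{eq;Hdecay}
 H_j-H_{j+1}\ge(\omega*D)_j+(M-CC_0)\,\omega_j\ge b_j^2 .
\end{equation}
By dominated convergence $H_j\to0$ as $j\to\infty$. Hence $H_j>0$.

Let $\beta=1/(2-2\theta)\in(1/2,3/4]$. By $(ii)$ we have $|E_k|\le C(Z_k^2+\omega_k)^\beta$. Jensen's inequality, \eqref{eq;omega} and \eqref{eq;Zb} then yield
$$(\omega*|E|)_j\le C\bigl((\omega*Z^2)_j+(\omega*\omega)_j\bigr)^\beta\le Cb_j^{2\beta}.$$
For $j\ge0$ we also have $\sum_{k\ge j}\omega_k\le C\omega_j^{3/4}\le C\omega_j^\beta\le Cb_j^{2\beta}$. Thus
\begin{equation}\label{eq;HLS}
 H_j^{1-\theta}\le Cb_j,\qquad j\ge0 .
\end{equation}

By concavity and \eqref{eq;Zb}--\eqref{eq;HLS},
$$H_j^\theta-H_{j+1}^\theta\ge\theta H_j^{\theta-1}(H_j-H_{j+1})\ge c\,b_j\ge c'Z_j .$$
Summing, we get $\sum_{k\ge j}Z_k\le CH_j^\theta$. In the same way, convexity gives
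$$H_{j+1}^{2\theta-1}-H_j^{2\theta-1}\ge(1-2\theta)H_j^{2\theta-2}(H_j-H_{j+1})\ge c .$$
So $H_j=O(j^{-1/(1-2\theta)})$, and we may take $\gamma=\theta/(1-2\theta)$.
\end{proof}

\section{Unique continuation from the light cone}\label{sec;uc}

Hypothesis $(iii)$ of Theorem \ref{thm;length} will be deduced from the following linear statement.

\begin{proposition}\label{prop;uc}
Let $\sL z=Vz$ on $\rr\times B$, where the matrix $V$ belongs to $L^\infty(\rr;L^{2p/(p-1)}(B))$ and $\|\bz(s)\|_\cH\le C(1+|s|)^2$. If $z(s)=0$ $\nu$-almost everywhere for every $s$, then $z\equiv0$.
\end{proposition}

There is nothing to prove when $\alpha>0$. For the rest of the section let $p=p_c$. Then $a=(N-1)/2$, and the hypothesis says that $z(s)\in H^1_0(B)$. Put
$$q=p+1=\frac{2(N+1)}{N-1},\qquad\text{so that}\qquad\frac1{q'}-\frac1q=\frac2{N+1}.$$

We shall map the cone conformally onto a wedge and apply the half-space uniqueness argument of Kenig, Ruiz and Sogge \cite{KRS87}. On $\rr^{N+1}$ use coordinates $(\mu,\eta,\xi)\in\rr\times\rr\times\rr^{N-1}$, and let
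$$\tb=-4\partial_\mu\partial_\eta-\Delta_\xi,\qquad X=\mu+\eta .$$
This is the wave operator in null coordinates. The uniform Sobolev inequality of \cite{KRS87} states that
\begin{equation}\label{eq;KRS}
 \|\varphi\|_{L^q}\le C_1\|P\varphi\|_{L^{q'}},\qquad\varphi\in C_c^\infty(\rr^{N+1}),
\end{equation}
for every constant coefficient operator $P$ with principal part $\tb$. The constant $C_1$ does not depend on the lower order terms.

\begin{lemma}\label{lem;carleman}
Let $\lambda>0$. If $e^{-\lambda X}\zeta\in L^q$ and $e^{-\lambda X}\tb\zeta\in L^{q'}$, then
$$\|e^{-\lambda X}\zeta\|_{L^q}\le C_1\|e^{-\lambda X}\tb\zeta\|_{L^{q'}} .$$
\end{lemma}

\begin{proof}
Let $P=e^{-\lambda X}\tb e^{\lambda X}=-4(\partial_\mu+\lambda)(\partial_\eta+\lambda)-\Delta_\xi$ and $G=e^{-\lambda X}\tb\zeta$. Apply \eqref{eq;KRS} to the transpose of $P$ and use the Hahn--Banach theorem. This gives $\psi\in L^q$ with $P\psi=G$ and $\|\psi\|_{L^q}\le C_1\|G\|_{L^{q'}}$.

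The function $h=\psi-e^{-\lambda X}\zeta\in L^q$ satisfies $Ph=0$. The imaginary part of the symbol of $P$ is a nonzero linear form, so $\hat h$ is supported in a hyperplane. Let $\phi$ be a Schwartz function on $\rr$ with $\hat\phi=1$ near $0$. Then $h$ is unchanged by convolution with $k^{-1}\phi(\cdot/k)$ in the direction normal to this hyperplane. Since $1<q<\infty$, these convolutions tend to $0$ in $L^q$ as $k\to\infty$. Hence $h=0$.
\end{proof}

We apply the lemma to vector-valued functions component by component, enlarging $C_1$ if necessary.

\begin{proof}[Proof of Proposition \ref{prop;uc}]
Put the vertex at the origin, so that $(t,x)=e^{-s}(-1,y)$. Write $x=(x_1,x')$ and $\ell=-t-x_1$, and set
$$
 \mu=\frac1\ell=\frac{e^s}{1-y_1},\qquad
 \eta=\frac{t^2-|x|^2}\ell=\frac{e^{-s}(1-|y|^2)}{1-y_1},\qquad
 \xi=\frac{x'}\ell=\frac{y'}{1-y_1}.
$$
This is a diffeomorphism of $\{|x|<-t\}$ onto the wedge $\{\mu>0,\ \eta>0\}$. It satisfies $-dt^2+dx^2=\ell^2(d\mu\,d\eta+d\xi^2)$. By the conformal covariance of the wave operator, $\tb(\ell^av)=\ell^{a+2}\Box v$ for every function $v$. Hence
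$$\zeta=(1-y_1)^az,\qquad W=(1-y_1)^2V$$
satisfy $\tb\zeta=W\zeta$ in the wedge. Extend both by zero to $\rr^{N+1}$.

We first check integrability. We have $d\mu\,d\eta\,d\xi=2(1-y_1)^{-N-1}ds\,dy$ and $aq=N+1$. Therefore
$$|\zeta|^q\,d\mu\,d\eta\,d\xi=2|z|^q\,ds\,dy,\qquad |W|^{\frac{N+1}2}d\mu\,d\eta\,d\xi=2|V|^{\frac{N+1}2}ds\,dy .$$
Since $2X\ge e^s+e^{-s}(1-|y|^2)$, we have $\int_Be^{-\lambda X}dy\le C_\lambda e^{-|s|}$ for each $\lambda>0$. Also $q<2p$ and $\frac{N+1}2<\frac{N+3}2=\frac{2p}{p-1}$. H\"older's inequality on $B$ now shows that
\begin{equation}\label{eq;weights}
 e^{-\lambda X}\zeta\in L^q(\rr^{N+1}),\qquad e^{-\lambda X}W\in L^{\frac{N+1}2}(\rr^{N+1}),\qquad\forall\lambda>0 .
\end{equation}
In particular $e^{-\lambda X}W\zeta\in L^{q'}$ for all $\lambda>0$.

Next we claim that $\tb\zeta=W\zeta$ in all of $\rr^{N+1}$. Let $\varphi\in C_c^\infty(\rr^{N+1})$. In the wedge, $1-y_1=2/(1+\mu\eta+|\xi|^2)$. So on the part of the wedge lying in the support of $\varphi$,
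$$s=\log\mu+O(1),\qquad 1-|y|^2\le4\mu\eta,\qquad|\zeta|\,d\mu\,d\eta\,d\xi\le C|z|\,ds\,dy .$$
Because $z(s)\in H_0^1(B)$, the Poincar\'e inequality in a boundary layer gives
\begin{equation}\label{eq;layer}
 \int_{1-|y|^2<\tau}|z(s)|\,dy\le C\tau^{3/2}(1+|s|)^2 .
\end{equation}
Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\varphi_\ep=\chi(\mu/\ep)\varphi$, and test the equation in the wedge with $\chi(\eta/\ep')\varphi_\ep$. Each cutoff depends on one null coordinate only, so its second derivative does not appear:
\begin{align*}
 \tb\bigl(\chi(\eta/\ep')\varphi_\ep\bigr)&=\chi(\eta/\ep')\,\tb\varphi_\ep-\frac4{\ep'}\chi'(\eta/\ep')\,\partial_\mu\varphi_\ep,\\
 \tb\varphi_\ep&=\chi(\mu/\ep)\,\tb\varphi-\frac4\ep\chi'(\mu/\ep)\,\partial_\eta\varphi .
\end{align*}
By \eqref{eq;layer}, the last term of the first line contributes $O(\sqrt{\ep'})$ for fixed $\ep$. The last term of the second line contributes $O(\sqrt\ep\,|\log\ep|^2)$. Letting $\ep'\to0$ and then $\ep\to0$ proves the claim.

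Finally, $\zeta=0$ on $\{X<0\}$. Suppose $\zeta\not\equiv0$, and let $c\ge0$ be the largest number such that $\zeta=0$ on $\{X<c\}$. By \eqref{eq;weights} there is $c'>c$ such that the $L^{(N+1)/2}$ norm of $W$ on $\{c<X<c'\}$ is at most $1/(2C_1)$. Lemma \ref{lem;carleman} and H\"older's inequality give
$$\|e^{-\lambda X}\zeta\|_{L^q}\le\tfrac12\|e^{-\lambda X}\zeta\|_{L^q}+C_1\|e^{-\lambda X}W\zeta\|_{L^{q'}(X>c')} .$$
For $\lambda\ge1$ the last term is at most $Ce^{-\lambda c'}$. Letting $\lambda\to\infty$, we find $\zeta=0$ on $\{X<c'\}$. This contradicts the choice of $c$.
\end{proof}

\section{No infinite spin for blow-up solutions}\label{sec;blowup}

We first study an arbitrary solution on $[0,\infty)\times B$ of
\begin{equation}\label{eq;forced}
 \sL w=f(w)+g,\qquad\sup_{s\ge0}\|\bw(s)\|_\cH<\infty,\qquad\|g(s)\|_{L^2}\le Ce^{-\kappa s},
\end{equation}
where $\kappa>0$. For integers $j\ge0$ put
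$$
 D_j=\int_j^{j+1}\!\!\int|w_s|^2\,d\nu\,ds,\qquad Z_j=\max_{s,s'\in[j,j+1]}\|\bw(s)-\bw(s')\|_\cH .
$$
The energy $E(s)$ is bounded. By \eqref{eq;energy}, the series $\sum D_j$ converges and $E(s)$ has a limit $E_\infty$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq;trace}
 \|w(s+h)-w(s)\|_{L^2(\nu)}^2\le D_j+D_{j+1},\qquad s\in[j,j+1],\quad0\le h\le1 .
\end{equation}
We shall write differences of the nonlinearity as
$$f(\phi)-f(\psi)=V[\phi,\psi](\phi-\psi),\qquad V[\phi,\psi]=\int_0^1Df\bigl(\psi+\sigma(\phi-\psi)\bigr)\,d\sigma .$$
The map $V$ is a continuous polynomial from $L^{2p}\times L^{2p}$ to $L^{2p/(p-1)}$.

\begin{proposition}\label{prop;limit}
Let $w$ satisfy \eqref{eq;forced}. Every sequence $s_n\to\infty$ has a subsequence along which $\bw(s_n+s)\to(Q,0)$ in $\cH$, locally uniformly in $s$, for some profile $Q$. These limits form a compact set $\cC\subset H^1(B)$ of critical points of $J$, and $J=E_\infty$ on $\cC$.
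\end{proposition}

\begin{proof}
By the first part of Lemma \ref{lem;compact}, a subsequence of $f(w(s_n+\cdot))$ converges in $L^1_\loc(\rr;L^2)$. By the second part, $\bw(s_n+\cdot)$ converges locally uniformly in $\cH$. The limit is a bounded solution of $\sL\bar w=f(\bar w)$ on $\rr\times B$.

For $0\le h\le1$, the function $z=\bar w(\cdot+h)-\bar w$ solves $\sL z=V[\bar w(\cdot+h),\bar w]\,z$. It vanishes $\nu$-almost everywhere, by \eqref{eq;trace}. Proposition \ref{prop;uc} gives $z=0$. Thus $\bar w$ is a profile $Q$, independent of $s$.

We have $J'(Q)=0$ by \eqref{eq;averaged}, and $J(Q)=E_\infty$ by continuity of the energy. The set $\cC$ is compact because $\cC\times\{0\}$ is the limit set of a precompact curve.
\end{proof}

The next proof is a compactness and uniqueness argument of the kind used in control theory (see \cite{BLR92}).

\begin{lemma}\label{lem;obs}
The sequences $D_j$ and $Z_j$ satisfy hypothesis $(iii)$ of Theorem \ref{thm;length}.
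\end{lemma}

\begin{proof}
Otherwise there are $\ep>0$ and $j_n\to\infty$ with
$$Z_{j_n}^2>\ep\,(\omega*Z^2)_{j_n}+n\bigl((\omega*D)_{j_n}+\omega_{j_n}\bigr).$$
Since $\omega_{j_n-k}\,\omega_k\le\omega_{j_n}$, it follows that for all $k\ge0$
\begin{equation}\label{eq;envelope}
 \frac{Z_k^2}{Z_{j_n}^2}\le\frac{(1+|k-j_n|)^4}\ep,\qquad\frac{D_k+\omega_k}{Z_{j_n}^2}\le\frac{(1+|k-j_n|)^4}n .
\end{equation}
Choose $s_n<s_n'$ in $[j_n,j_n+1]$ at which the maximum defining $Z_{j_n}$ is attained. For $s\ge-s_n$ set
$$z_n(s)=\frac{w(s_n'+s)-w(s_n+s)}{Z_{j_n}},\qquad g_n(s)=\frac{g(s_n'+s)-g(s_n+s)}{Z_{j_n}} .$$
Then $\|\bz_n(0)\|_\cH=1$ and
$$\sL z_n=V_nz_n+g_n,\qquad V_n(s)=V[w(s_n'+s),w(s_n+s)].$$
Note that $\|g(s)\|_{L^2}^2\le C\omega_k$ on $[k,k+2]$. So \eqref{eq;trace} and \eqref{eq;envelope} give
\begin{gather*}
 \|\bz_n(s)\|_\cH\le C_\ep(1+|s|)^2,\\
 \|z_n(s)\|_{L^2(\nu)}+\|g_n(s)\|_{L^2}\le Cn^{-1/2}(1+|s|)^2 .
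\end{gather*}
Also $\|V_nz_n\|_{L^2}\le C\|z_n\|_{H^1}$.

By Proposition \ref{prop;limit} we may assume that $V_n\to Df(Q)$ in $L^{2p/(p-1)}$, locally uniformly in $s$, for some profile $Q$. By Lemma \ref{lem;compact} we may also assume that $z_n\to z$ in $L^p_\loc(\rr;L^{2p})$. Then $V_nz_n+g_n\to Df(Q)z$ in $L^1_\loc(\rr;L^2)$. The same lemma now gives $\bz_n\to\bz$ locally uniformly in $\cH$.

The limit solves $\sL z=Df(Q)z$, grows at most quadratically, and vanishes $\nu$-almost everywhere. By Proposition \ref{prop;uc} it is zero. This contradicts $\|\bz(0)\|_\cH=1$.
\end{proof}

\begin{proposition}\label{prop;nospin}
Let $w$ satisfy \eqref{eq;forced}. Then $\sum_jZ_j<\infty$, and there are a profile $Q$ and $\gamma>0$ such that $\|\bw(s)-(Q,0)\|_\cH=O(s^{-\gamma})$.
\end{proposition}

\begin{proof}
We apply Theorem \ref{thm;length} with $E_j=E(j)-E_\infty$. Hypothesis $(i)$ follows from \eqref{eq;energy}, and $(iii)$ is Lemma \ref{lem;obs}. It remains to check $(ii)$.

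Use \eqref{eq;averaged} on $[j,j+1]$. Since $J'$ is Lipschitz on bounded subsets of $\cV$, we obtain
$$\|J'(w(j))\|_{\cV^*}\le C(Z_j+\omega_j).$$
The identity $w(j+1)-w(j)=\int_j^{j+1}w_s\,ds$ gives $\|w_s(j)\|_{L^2}\le2Z_j$. By Proposition \ref{prop;limit}, for large $j$ the function $w(j)$ lies in the neighborhood of $\cC$ where \eqref{eq;LS} holds, with $J_0=E_\infty$. As $Z_j$ is bounded and $\theta\le1/2$,
$$|E_j|^{1-\theta}\le|J(w(j))-E_\infty|^{1-\theta}+CZ_j^{2-2\theta}\le C(Z_j+\omega_j).$$

Theorem \ref{thm;length} gives $\sum_{k\ge j}Z_k=O(j^{-\gamma})$. So $\bw(s)$ converges at this rate, and Proposition \ref{prop;limit} identifies the limit.
\end{proof}

\begin{remark}\label{rem;KG}
For $\Box u+u=u^3$ in $\rr^3$, the equation in similarity variables is $\sL w=w^3-e^{-2s}w$. Hamza and Zaag \cite{HZ12} proved that $\bw$ is bounded in $\cH$ at every non-characteristic point. Hence Proposition \ref{prop;nospin} applies, with $g=-e^{-2s}w$.
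\end{remark}

To reach the blow-up surface we must leave the light cone. The following lemma is a version, for arbitrary solutions, of the rigidity theorem that Merle and Zaag \cite{MZ15} proved for the family \eqref{eq;kappa}.

\begin{lemma}\label{lem;outside}
Let $R>1$. Let $w^1$ and $w^2$ solve $\sL w=f(w)$ on $\rr\times B_R$ and be bounded in $\cH_R$. If they agree on $\rr\times B$, then they agree on $\rr\times B_R$.
\end{lemma}

\begin{proof}
Let $z=w^1-w^2$ and $V=V[w^1,w^2]$. By translation in $s$, it suffices to show $z(0)=0$. For $s\le0$ put
$$R(s)=1+(R-1)e^s,\qquad\Sigma_s=\{1<|y|<R(s)\}.$$
In the variables $(t,x)$, the region $\{s\le0,\ |y|<R(s)\}$ is a truncated backward light cone. Let $s_0\to-\infty$ in \eqref{eq;duhamel} and use finite speed of propagation. In this region we obtain
$$\bz(s)=\int_{-\infty}^sS(s-\sigma)\bigl(0,\mathbf 1_{\Sigma_\sigma}V(\sigma)z(\sigma)\bigr)\,d\sigma .$$
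So the bounded function $\phi(s)=\|z(s)\|_{L^{2p}(\Sigma_s)}$ satisfies
$$\phi(s)\le C\int_{-\infty}^sk(\sigma)\phi(\sigma)\,d\sigma,\qquad k(\sigma)=\|V(\sigma)\|_{L^{2p/(p-1)}(\Sigma_\sigma)} .$$
The shell $\Sigma_\sigma$ has volume $O(e^\sigma)$. By H\"older's inequality, for some $c>0$,
$$k(\sigma)\le Ce^{c\sigma}\bigl(\|w^1(\sigma)\|_{L^{2p+2}}+\|w^2(\sigma)\|_{L^{2p+2}}\bigr)^{p-1}.$$
By \eqref{eq;strichartz}, $k$ is integrable on $(-\infty,0]$. Gronwall's lemma gives $\phi=0$.
\end{proof}

\begin{proposition}\label{prop;wide}
Let $x_0$ be non-characteristic with slope $\delta$, and let $1<R<1/\delta$. Then $\bw(s)$ converges in $\cH_R$ as $s\to\infty$. On $B$ the limit is $(Q,0)$, where $Q$ is a nonzero profile.
\end{proposition}

\begin{proof}
By Proposition \ref{prop;bound}, a translate of $w$ in $s$ satisfies \eqref{eq;forced} with $g=0$. So $\bw(s)\to(Q,0)$ in $\cH$, by Proposition \ref{prop;nospin}.

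By Lemma \ref{lem;compact}, every sequence $s_n\to\infty$ has a subsequence along which $\bw(s_n+\cdot)$ converges in $\cH_R$ to a bounded solution on $\rr\times B_R$. All these limits equal $Q$ on $\rr\times B$. By Lemma \ref{lem;outside} they coincide, so $\bw(s)$ converges in $\cH_R$.

Suppose $Q=0$. Then Lemma \ref{lem;outside}, with $w^2=0$, shows that $\bw(s)\to0$ in $\cH_R$. In other words, the data of the solutions \eqref{eq;rescaled} on $\{-1\}\times B_R$ tend to zero. For small $\lambda$, the solution $u_\lambda$ then exists in the whole light cone over this ball. The vertex of that cone is at time $R-1>0$, which contradicts the definition of $T(x_0)$.
\end{proof}

Propositions \ref{prop;nospin} and \ref{prop;wide} together prove Theorem \ref{thm;blowup}. For Theorem \ref{thm;cone} we also need the continuity of the blow-up time with respect to the data. Near points with a profile in \eqref{eq;kappa}, this was shown in \cite{MZ15}.

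\begin{lemma}\label{lem;cont}
Suppose that the data of solutions $u_n$ converge to those of $u$ in $H^1_\loc\times L^2_\loc$. Then the blow-up times satisfy $T_n(x)\to T(x)$ in $(0,\infty]$ for every $x$.
\end{lemma}

\begin{proof}
Stability on compact cones gives $\liminf T_n(x)\ge T(x)$, and $u_n\to u$ in $L^2_\loc(\cD)$. Suppose that $T_n(x)\ge\tau>T(x)$ along a subsequence.

Choose $\delta\in(0,1)$ with $T(x)<\delta\tau$. Since $T>0$, the function $x'\mapsto T(x')+\delta|x'-x|$ attains its minimum at some point $x_*$. By the triangle inequality, $x_*$ is non-characteristic with slope $\delta$. Moreover
$$T(x_*)+|x_*-x|\le T(x)/\delta<\tau .$$
So a fixed neighborhood of $(T(x_*),x_*)$ lies in the domain of every $u_n$ in the subsequence. By Lemma \ref{lem;apriori}, these $u_n$ are bounded in $H^1$ of a smaller neighborhood $U$. Hence $\nabla_{t,x}u\in L^2(U\cap\cD)$.

On the other hand, let $Q\ne0$ be the profile at $x_*$. By Theorem \ref{thm;blowup} and \eqref{eq;derivs}, as $r\to0$,
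$$
 r^{1+2\alpha}\int_{|x'-x_*|<r}|\nabla_{t,x}u(T(x_*)-r,x')|^2dx'\to\int_B\bigl(|\nabla Q|^2+|aQ+y\cdot\nabla Q|^2\bigr)dy .
$$
The limit is positive, and $r^{-1-2\alpha}$ is not integrable at $0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;cone}]
The function $T_\lambda(x)=(T(x_0+\lambda x)-T(x_0))/\lambda$ is the blow-up time of the solution $u_\lambda$ in \eqref{eq;rescaled}. It is $1$-Lipschitz and vanishes at $0$.

Take $R$ as in Proposition \ref{prop;wide}. Extend the data of $u_\lambda$ from $\{-1\}\times B_R$ to $\{-1\}\times\rr^N$ by a fixed bounded extension operator. Let $\widetilde T_\lambda$ be the blow-up time of the resulting solution. The extended data converge as $\lambda\to0$. By Lemma \ref{lem;cont}, $\widetilde T_\lambda$ converges pointwise.

Let $|x|<(R-1)/2$. Then $T_\lambda(x)\le|x|<R-1-|x|$. A backward light cone with vertex $(\tau,x)$, where $-1<\tau<R-1-|x|$, meets $\{t=-1\}$ inside $B_R$. By finite speed of propagation, $\widetilde T_\lambda(x)=T_\lambda(x)$.

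So $T_\lambda$ converges near $0$. The relation $T_\lambda(kx)=kT_{k\lambda}(x)$, for $k>0$, extends the convergence to all $x$. The Lipschitz bound makes it locally uniform.
\end{proof}

\section{No infinite spin for global solutions}

In this section $p=p_c$, and $u$ has self-similar decay. The conformal inversion turns timelike infinity into the vertex of a backward cone, as in \cite{BZ09,DZ14}. This lets us use Proposition \ref{prop;nospin} again.

After a scaling and a time translation, we may assume that the data are given at $t=1$ and supported in $\{|x|\le1/3\}$. Then
\begin{equation}\label{eq;normalized}
 |u|\le Ct^{-a},\qquad u=0\ \text{ for }|x|\ge t-\tfrac23 .
\end{equation}
For $s\ge0$ and $y\in B$ define
\begin{equation}\label{eq;w-global}
 w(s,y)=t^au(t,ty),\qquad\text{where }t=\frac{e^s}{1-|y|^2}.
\end{equation}

\begin{lemma}\label{lem;global}
The function $w$ satisfies \eqref{eq;forced} with $g=0$.
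\end{lemma}

\begin{proof}
For $|x|<t$ put
$$(\hat t,\hat x)=\frac{(-t,x)}{t^2-|x|^2},\qquad\hat u(\hat t,\hat x)=(t^2-|x|^2)^au(t,x).$$
Since $|\hat t|\ge1/t$, the function $\hat u$ is defined and smooth on $\{|\hat x|<-\hat t\le1\}$. By conformal invariance it solves $\Box\hat u=f(\hat u)$ there. In similarity variables with vertex at the origin, it becomes \eqref{eq;w-global}.

By \eqref{eq;normalized}, $w$ is bounded, and $\bw(0)$ is smooth and supported in $\{|y|\le1/2\}$. Solve the linear problem with data $\bw(0)$ and the bounded source $f(w)$. By finite speed of propagation, its solution agrees with $w$ in the open cylinder. So \eqref{eq;duhamel} holds, and the decay of $S$ shows that $\bw$ is bounded in $\cH$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;global}]
By Lemma \ref{lem;global} and Proposition \ref{prop;nospin}, $\bw(s)\to(Q,0)$ in $\cH$ for a profile $Q$. Fix $b\in(0,1)$. For large $t$ and $|y|<b$ we have $t^au(t,ty)=w(\log t+\log(1-|y|^2),y)$. Hence
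$$\|t^au(t,t\,\cdot)-w(\log t)\|_{L^2(|y|<b)}\le\int_{\log t+\log(1-b^2)}^{\log t}\|w_s(s)\|_{L^2}\,ds\to0 .$$
The functions $t^au(t,t\,\cdot)$ are uniformly bounded and supported in $B$. So they converge to $Q\mathbf 1_B$ in $L^k(\rr^N)$ for every finite $k$. Dilations act continuously on $L^k(\rr^N)$, so the limit is unchanged when we undo the normalization.

Since $a(p+1)=N+1$,
$$\iint|u|^{p+1}\,dx\,dt=\int\|t^au(t,t\,\cdot)\|_{L^{p+1}}^{p+1}\,\frac{dt}t .$$
This is infinite if $Q\ne0$. Suppose $Q=0$. Then $\|f(w)\|_{L^2}=o(\|\bw\|_\cH)$, so \eqref{eq;duhamel} and Gronwall's lemma show that $\bw$ decays exponentially. The integral of $|u|^{p+1}$ over $\{t^2-|x|^2\ge t\ge1\}$ equals $\int_0^\infty\!\int_B|w|^{p+1}dy\,ds$, which is therefore finite. By \eqref{eq;normalized}, the rest of the support of $u$ is bounded. Thus $u\in L^{p+1}$.
\end{proof}

\end{document}
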